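\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cz}{{\mathbb C}}
\newcommand{\gz}{{\mathbb Z}}
\newcommand{\nz}{{\mathbb N}}
\newcommand{\rz}{{\mathbb R}}
\newcommand{\tz}{{\mathbb T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\scrS}{\mathscr{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Parameter-elliptic operators with empty spectrum]{Parameter-elliptic
differential operators\\ with empty spectrum}
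\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elliptic systems of differential operators are constructed which have rays of
minimal growth but no spectrum. They exist in the Shubin class in every dimension,
on every torus of dimension at least two, and as Dirichlet problems in bounded
domains. For closed surfaces, and for the Shubin class on the line, the exact
threshold is found: an operator of order $d$ with empty spectrum exists if and only
if the eigenvalues of the principal symbol are allowed to range over a sector of
opening larger than $\pi d/2$.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

In \cite{Agmo}, Agmon based the spectral theory of non-selfadjoint elliptic operators
on the notion of a ray of minimal growth. Let $P$ be an elliptic system of order $d$ on
a closed manifold of dimension $n$. It is called \emph{parameter-elliptic} if some ray
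from the origin contains no eigenvalue of the principal symbol $p$. The resolvent then
exists far out on this ray and decays like $|\lambda|^{-1}$, and the spectrum is
discrete. This is the hypothesis under which Seeley \cite{Seel67} constructed complex
powers and under which resolvent traces are expanded; for the Shubin class see
\cite{Shub} and the recent paper of Seiler \cite{Seil}. The present paper concerns the
most basic spectral question about such operators: \emph{does a parameter-elliptic
differential operator always have an eigenvalue?}

Two classical sufficient conditions are known; see \cite[Section 2]{Sjos} for a survey.
If rays of minimal growth divide the plane into angles smaller than $\pi d/n$, the
generalized eigenfunctions are complete. This goes back to Keldysh \cite{Keld} and Agmon
\cite{Agmo}, and has been extended to conical singularities in \cite{EKS,Krai}. If there
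is only one ray, Lidskii's theorem produces eigenvalues as soon as some coefficient of
the resolvent trace expansion is different from zero. The leading coefficient is a
multiple of the integral of $\tr p^{-n/d}$ over the co-sphere bundle. When it does not
vanish, Agranovich and Markus \cite{AgMa} determined the order of growth of the
counting function.

In the opposite direction, Seeley \cite{Seel86} found elliptic operators on the circle
with empty spectrum. Their principal symbols take all arguments, so there is no ray of
minimal growth. The complex Airy operator $D_x^2+ix$ on $\rz$ has such rays and empty
spectrum \cite{Almo}, and a related pencil without eigenvalues is discussed in
\cite[Section 2]{AbRo}. These operators, however, are not elliptic in Shubin's sense,
and the corresponding operators on the torus (cf.\ Section \ref{sec:torus}) are not
elliptic either. We are not aware of an earlier example of a parameter-elliptic
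differential operator with empty spectrum, either on a compact manifold or in the
Shubin class.

We show that the answer to the question is negative:
\begin{itemize}
\item There are constant matrices $A,B,C$ such that $AD_x+Bx+C$ is parameter-elliptic
in the Shubin class on $\rz$ and has empty spectrum. Such operators of order one and
two exist on every $\rz^n$ (Theorem \ref{thm:shubin}).
\item On every torus $\tz^n$, $n\ge2$, there are parameter-elliptic systems of order
one and two with real-analytic coefficients and empty spectrum
(Theorem \ref{thm:torus}). For $n\ge3$ there are parameter-elliptic Dirichlet problems
with empty spectrum in bounded domains of $\rz^n$ (Theorem \ref{thm:dirichlet}).
\end{itemize}
In all these examples the eigenvalues of the principal symbol can be confined to a
sector (a double sector if $d=1$) of any prescribed opening larger than $\pi d/2$.
This is optimal in the lowest dimension in which the phenomenon occurs:
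\begin{itemize}
\item On closed surfaces, and in the Shubin class on $\rz$, a sector of opening
$\omega$ admits an operator of order $d$ with empty spectrum if and only if
$\omega>\pi d/2$ (Theorem \ref{thm:threshold}).
\end{itemize}
Thus, in this dimension, the angle below which the theorem of Keldysh and Agmon gives a
complete system of generalized eigenfunctions is also the angle above which there may be
none at all.

The construction starts from the mechanism behind Seeley's example, namely an ordinary
differential equation whose monodromy does not depend on the spectral parameter. In
place of a scalar equation we use a $2\times2$ system on $\cz\setminus\{0\}$ which is a
pull-back of Airy's equation. The main step is the substitution $z=\mu u^N$, where $u$
is the independent variable, $\mu^2$ is the spectral parameter, and $N$ is large. It
turns the system into a harmonic oscillator in the Bargmann representation, perturbed by
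terms of first and second degree in $\mu$. For large $N$ the principal symbol of this
pencil only sees the original coefficients near the circle $|u|=1$, where we can control
them. A linearization of twice the usual size then gives a first order operator, and the
Weil--Brezin--Zak transform carries it to the torus.

All our examples are systems. We do not decide whether scalar differential operators
can behave in this way. In dimension $n\ge3$ the openings between $\pi d/n$ and
$\pi d/2$, which include the strongly elliptic case, also remain open.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rays of minimal growth}\label{sec:rays}

In this section we fix the terminology and collect the standard facts which will be
used. We consider two kinds of differential operators of order $d\in\nz$. The first are
operators on sections of a vector bundle over a closed manifold of dimension $n$; here
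we put $m=n$. The second are operators of \emph{Shubin type} on $\rz^n$,
$$P=\sum_{|\alpha|+|\beta|\le d}c_{\alpha\beta}\,x^\alpha D_x^\beta,\qquad
  p(x,\xi)=\sum_{|\alpha|+|\beta|=d}c_{\alpha\beta}\,x^\alpha\xi^\beta,$$
with constant square matrices $c_{\alpha\beta}$ and $D_x=-i\partial_x$; here we put
$m=2n$. The principal symbol $p$ is considered for $\xi\neq0$ in the first case and for
$(x,\xi)\ne0$ in the second. An elliptic operator is always realized in $L^2$, with the
(Shubin--)Sobolev space of order $d$ as its domain. Let
$$\Sigma(\omega)=\{\lambda\in\cz\setminus\{0\}\mid |\arg\lambda|\le\omega/2\}.$$

\begin{definition}
Let $0<\omega<2\pi$ if $d$ is even, and $0<\omega<\pi$ if $d$ is odd; such $\omega$ are
called admissible. We say that $P$ has \emph{aperture} $\omega$ if all eigenvalues of
its principal symbol lie in $\Sigma(\omega)$ for even $d$, and in
$\Sigma(\omega)\cup(-\Sigma(\omega))$ for odd $d$.
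\end{definition}

For odd $d$ the principal symbol is odd, so a double sector cannot be avoided. An
operator is parameter-elliptic precisely if some non-zero multiple of it has an
admissible aperture. The following is known for parameter-elliptic $P$.
\begin{itemize}
\item[(F1)] On a ray which contains no eigenvalue of $p$, the resolvent exists for large
$|\lambda|$ and has norm $O(|\lambda|^{-1})$. The resolvent is compact, so the spectrum
consists of eigenvalues. Eigenfunctions are smooth, and belong to $\scrS(\rz^n)$ in the
Shubin case. See \cite{Seel67,Shub}.
\item[(F2)] If finitely many such rays divide the plane into angles smaller than
$\pi d/m$, the generalized eigenfunctions span a dense subspace of $L^2$. In particular,
the spectrum is infinite. See \cite{Agmo} and \cite[Corollary XI.9.31]{DuSc}.
\item[(F3)] If $d=m=2$ and $P$ has an admissible aperture, then
$$\lim_{t\to+\infty}t\,\Tr(P+t)^{-2}=(2\pi)^{-n}\iint\tr\,(p(x,\xi)+1)^{-2}\,dxd\xi .$$
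This is the leading term of the resolvent trace expansion, cf.\ \cite{Seel67} and
\cite[Section 5]{Seil}.
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A system with constant monodromy}\label{sec:ode}

Let $u$ be a complex variable and $\vartheta=u\,\partial_u$. Let $c\neq0$ and let
$\alpha,\beta$ be holomorphic near the closed unit disc, with $\alpha(0)=\beta(0)=1$.
Define
\begin{equation}\label{eq:A}
 \calA(u)=\frac cu\left[(\vartheta\beta-\beta)\begin{pmatrix}1&0\\0&1\end{pmatrix}
 +\Big(\frac32\vartheta\alpha-\alpha\Big)\begin{pmatrix}0&1\\ \alpha&0\end{pmatrix}\right].
\end{equation}
This matrix has the eigenvectors $(1,\pm\sqrt\alpha)^t$ and the eigenvalues
\begin{equation}\label{eq:g}
 g_\pm=\vartheta\phi_\pm,\qquad \phi_\pm=\frac cu\big(\beta\pm\alpha^{3/2}\big).
\end{equation}
Near $u=0$ we use the branch with $\sqrt{\alpha(0)}=1$. Then $g_+$ has a simple pole at
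$0$, while $\phi_-$ is holomorphic and therefore $g_-(0)=0$. In particular,
$\det\calA=g_+g_-$ is holomorphic at $0$. Finally, put
$$\Theta=\vartheta+\frac16\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$

\subsection{The monodromy}

\begin{lemma}\label{lem:monodromy}
Let $\alpha,\beta$ be polynomials and $\lambda\in\cz$. If
$U:\cz\setminus\{0\}\to\cz^2$ is holomorphic and $\Theta U=\lambda\calA U$, then $U=0$.
\end{lemma}

\begin{proof}
Let $\kappa=\frac32c\lambda$ and let $y=(y_1,y_2)^t$ solve the Airy system
\begin{equation}\label{eq:airy}
 y_1'(t)=\kappa\,y_2(t),\qquad y_2'(t)=\kappa\,t\,y_1(t).
\end{equation}
On the universal covering of $\cz\setminus\{0\}$ set $t=u^{-2/3}\alpha(u)$ and
$$U_y(u)=e^{\lambda c\beta(u)/u}
  \begin{pmatrix}u^{-1/6}\,y_1(t)\\ u^{1/6}\,y_2(t)\end{pmatrix}.$$
Since $\kappa\,\vartheta t=c\lambda u^{-2/3}(\frac32\vartheta\alpha-\alpha)$ and
$\vartheta(\beta/u)=(\vartheta\beta-\beta)/u$, the chain rule gives
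$\Theta U_y=\lambda\calA U_y$. A fundamental system of \eqref{eq:airy} is mapped to a
fundamental system.

By the power series recursion for \eqref{eq:airy}, the solutions with $y(0)=(1,0)^t$ and
$y(0)=(0,1)^t$ have the form $(f_1(t^3),t^2f_2(t^3))^t$ and $(tf_3(t^3),f_4(t^3))^t$,
with entire functions $f_j$. Now $t^3=u^{-2}\alpha^3$ is single-valued. Hence the
corresponding $U_y$ are equal to $u^{-1/6}$ and $u^{1/6}$, respectively, times a
single-valued function. The monodromy around $0$ therefore has the eigenvalues
$e^{\pm i\pi/3}$, neither of which is $1$.
\end{proof}

\subsection{Choice of the coefficients}

\begin{lemma}\label{lem:coefficients}
Let $0<\eps<\pi/2$. There exist $c\ne0$ and polynomials $\alpha,\beta$ with
$\alpha(0)=\beta(0)=1$ such that
\begin{itemize}
\item[(A1)] $\det\calA(u)\neq0$ for $|u|\le1$,
\item[(A2)] for $|u|=1$, both eigenvalues $g$ of $\calA(u)$ satisfy
$|\arg g|<\frac\pi2+\eps$.
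\end{itemize}
\end{lemma}

\begin{proof}
It suffices to find $\alpha,\beta$ which are holomorphic near the closed unit disc.
Indeed, if we replace them by their Taylor polynomials at $0$, the resulting matrices
converge to $\calA$ uniformly on $|u|=1$. Their determinants are holomorphic, hence
converge uniformly on $|u|\le1$. So (A1) and (A2) hold for Taylor polynomials of high
degree.

Choose $\delta>0$ with $\arctan\delta<\eps$ and consider
$$\Phi(s)=\frac{(s-1)^2}{s},\qquad
 \Delta=\big\{|s-\delta|^2\le1+\delta^2\big\}=\big\{|s|^2-1\le2\delta\re s\big\}.$$
The pole $0$ and the critical point $1$ of $\Phi$ lie in the interior of the disc
$\Delta$. The other pole $\infty$ and the other critical point $-1$ lie outside
$\Delta$. On $\partial\Delta$ we have $s-s^{-1}\ne0$ and
$$\re(s-s^{-1})=\frac{2\delta(\re s)^2}{|s|^2}\ge0,\qquad
  \Big|\arg\frac{s}{s-\delta}\Big|\le\arcsin\frac{\delta}{\sqrt{1+\delta^2}}=\arctan\delta .$$
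Since $(s-\delta)\Phi'(s)=\frac{s-\delta}{s}(s-s^{-1})$, it follows that
\begin{equation}\label{eq:tangent}
 \big|\arg\big((s-\delta)\Phi'(s)\big)\big|<\frac\pi2+\eps,\qquad s\in\partial\Delta .
\end{equation}

Let $r\mapsto s(r)$ be a M\"obius map of the closed unit disc onto $\Delta$ with
$s(0)=1$. Then
$$\varphi(r):=\Phi(s(r))=\frac{b\,r^2}{(1-b_0r)(1-b_1r)},\qquad b\ne0,\quad |b_0|>1>|b_1|.$$
Put $r_0=1/b_0$ and
$$u=u(r)=\frac{r^2-r_0^2}{1-\overline{r_0}^{\,2}r^2}.$$
An even function of $r$ which is holomorphic near $|r|\le1$ is a holomorphic function of
$u$ near $|u|\le1$. The even and the odd part of $\varphi$ are
$$\varphi_e=\frac{b\,r^2(1+b_0b_1r^2)}{(1-b_0^2r^2)(1-b_1^2r^2)},\qquad
  \varphi_o=\frac{b\,(b_0+b_1)\,r^3}{(1-b_0^2r^2)(1-b_1^2r^2)}.$$
Thus $u\varphi_e$ is holomorphic, and $u\varphi_o=r^3h(r^2)$ with $h$ holomorphic and
without zeros near the closed unit disc. As $\varphi$ is regular at $-r_0$, both
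functions take the same value $c=r_0^3h(r_0^2)\ne0$ at $r_0$. Define
$$\beta=\frac{u\varphi_e}{c},\qquad \alpha=\rho^2,\qquad
  \rho=\frac r{r_0}\Big(\frac{h(r^2)}{h(r_0^2)}\Big)^{1/3},$$
with the cube root chosen so that $\rho(r_0)=1$. Then $\alpha,\beta$ are holomorphic
functions of $u$, equal to $1$ at $u=0$, and $\varphi(\pm r)=c(\beta\pm\rho^3)/u$. By
\eqref{eq:g}, the eigenvalues of $\calA(u(r))$ are $g(r)$ and $g(-r)$, where
$$g(r)=u(r)\,\varphi'(r)/u'(r).$$

In the closed unit disc, $\varphi'$ and $u'$ have a simple zero at $0$ and no other
zero, and the only pole of $\varphi'$ is a double one at $r_0$. So $g$ has a simple pole
at $r_0$, a simple zero at $-r_0$, and no other zeros or poles. Hence
$\det\calA=g(r)g(-r)$ has no zero, which is (A1).

The map $s\mapsto u$ is an orientation preserving covering of the unit circle by
$\partial\Delta$. On the boundary, $g=d\Phi/d\log u$ is therefore a positive multiple of
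$d\Phi/d\log(s-\delta)=(s-\delta)\Phi'(s)$. Now (A2) follows from \eqref{eq:tangent}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Operators in the Shubin class}\label{sec:shubin}

Fix $0<\eps<\pi/2$ and a matrix $\calA$ as in Lemma \ref{lem:coefficients}. It is a
Laurent polynomial containing only the powers $u^{-1},\dots,u^k$, for some $k\ge1$. Let
$$a=\frac{x+\partial_x}{\sqrt2},\qquad a^*=\frac{x-\partial_x}{\sqrt2},\qquad
  w=\frac{x-i\xi}{\sqrt2}.$$
Then $aa^*=a^*a+1$, and $a^*$ and $a$ have the principal symbols $w$ and $\overline w$.
The Bargmann transform maps $\scrS(\rz)$ injectively into the entire functions of a
variable $z$. It turns $a^*$ into multiplication by $z$ and $a$ into $\partial_z$, see
\cite[Chapter 1]{Foll}.

\subsection{A quadratic pencil}

Let $e_1,e_2$ be the standard basis of $\cz^2$ and $e_\pm=e_1\pm e_2$. For an integer
$N>k$ we define two $2\times2N$ matrices by listing their columns:
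\begin{align*}
 X(u)&=\big(e_-,\ ue_1,\ ue_2,\ \dots,\ u^{N-1}e_1,\ u^{N-1}e_2,\ u^Ne_2\big),\\
 Y(u)&=\big(e_+,\ ue_1,\ ue_2,\ \dots,\ u^{N-1}e_1,\ u^{N-1}e_2,\ u^Ne_2\big).
\end{align*}
Let $E$ be the $2N\times2N$ matrix whose only non-zero entry is a $1$ in the lower left
corner, and let
$$K=\diag\big(\tfrac16,\ 1+\tfrac16,\ 1-\tfrac16,\ \dots,\
   N-1+\tfrac16,\ N-1-\tfrac16,\ N-\tfrac16\big).$$

\begin{lemma}\label{lem:XY}
\begin{itemize}
\item[a$)$] $X=Y(1-2u^{-N}E)$ and $\Theta X=YK$.
\item[b$)$] Let $\zeta\neq0$ and $v\in\cz^{2N}$. If $X(u)v=0$ for all $u$ with
$u^N=\zeta$, then $v=0$.
\item[c$)$] There are constant $2N\times 2N$ matrices $A_0,A_1$ with
$\calA X=Y(A_0+u^NA_1)$, and $A_0$ is invertible.
\end{itemize}
\end{lemma}

\begin{proof}
a) holds because $e_-=e_+-2e_2$ and $\Theta e_-=\frac16e_+$, while the remaining columns
of $X$ are eigenvectors of $\Theta$.

b) Replacing $u^N$ by $\zeta$ turns $X(u)v$ into a polynomial of degree at most $N-1$
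with $N$ zeros. Its coefficients vanish. They give $v_2=\dots=v_{2N-1}=0$ and
$v_1e_-+\zeta v_{2N}e_2=0$, hence $v=0$.

c) Let $\calO$ be the ring of holomorphic germs at $0$ and
$$\calO_\pm=\{U\in\calO^2\mid U(0)\in\cz e_\pm\}.$$
In terms of the eigenvectors $f_\pm=(1,\pm\sqrt\alpha)^t$ of $\calA$ we have
$\calO_-=u\calO f_+\oplus\calO f_-$ and $\calO_+=\calO f_+\oplus u\calO f_-$. The
eigenvalue $g_+$ has a simple pole at $0$, so $g_-$ has a simple zero by (A1). Therefore
\begin{equation}\label{eq:lattice}
 \calA:\calO_-\longrightarrow\calO_+\quad\text{is bijective.}
\end{equation}
The columns of $X$ belong to $\calO_-$. Hence the columns of $\calA X$ are polynomials in
$\calO_+$ of degree at most $N+k\le2N-1$. Every such polynomial is a linear combination
of the columns of $Y$ and $u^NY$. This gives $A_0$ and $A_1$.

Suppose $A_0v=0$. Then $\calA Xv\in u^N\calO_+$, so $Xv\in u^N\calO_-$ by
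\eqref{eq:lattice}. This forces $v_1=\dots=v_{2N-1}=0$ and $v_{2N}e_2\in\cz e_-$. Thus
$v=0$.
\end{proof}

We can now introduce the pencil
\begin{equation}\label{eq:pencil}
 L(\mu)=Na^*a+K-\mu\,(2NE\,a+A_1a^*)-\mu^2A_0,\qquad\mu\in\cz,
\end{equation}
acting on $\cz^{2N}$-valued functions on $\rz$. Its parameter-dependent principal symbol
is
$$\ell(w,\mu)=N|w|^2-\mu\,(2NE\,\overline w+A_1w)-\mu^2A_0 .$$

\begin{proposition}\label{prop:injective}
$L(\mu)$ is injective on $\scrS(\rz,\cz^{2N})$ for every $\mu\in\cz$.
\end{proposition}

\begin{proof}
$L(0)=Na^*a+K$ is positive definite. Let $\mu\ne0$, and let $F$ be the Bargmann transform
of an element of the kernel. Then $F$ is entire and
\begin{equation}\label{eq:bargmann}
 NzF'+KF-2N\mu EF'=\mu^2A_0F+\mu zA_1F .
\end{equation}
Put $z=\mu u^N$ and $U(u)=X(u)F(z)$. By Lemma \ref{lem:XY}.a) and c),
\begin{align*}
 \Theta U&=(\Theta X)F+X\,NzF'=Y\big(KF+NzF'-2N\mu EF'\big),\\
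 \mu^2\calA U&=Y\big(\mu^2A_0F+\mu zA_1F\big).
\end{align*}
So \eqref{eq:bargmann} gives $\Theta U=\mu^2\calA U$, and $U=0$ by Lemma
\ref{lem:monodromy}. Lemma \ref{lem:XY}.b) now shows that $F(z)=0$ for all $z\neq0$.
\end{proof}

\begin{proposition}\label{prop:symbol}
Let $N$ be sufficiently large. If $w\neq0$ and $\det\ell(w,\mu)=0$, then $\mu\neq0$ and
$|\arg\mu^2|<\frac\pi2+\eps$.
\end{proposition}

\begin{proof}
Since $\ell(w,0)=N|w|^2$, we have $\mu\ne0$. With $\zeta=w/\mu$ we can write
$$\ell(w,\mu)=N|w|^2(1-2\zeta^{-1}E)-\mu^2(A_0+\zeta A_1).$$
Hence, by Lemma \ref{lem:XY}.a) and c),
$$Y(u)\,\ell(w,\mu)=\big(N|w|^2-\mu^2\calA(u)\big)X(u)\qquad\text{whenever }u^N=\zeta .$$
Let $v\ne0$ be in the kernel of $\ell(w,\mu)$. By Lemma \ref{lem:XY}.b) there is such a
$u$ with $X(u)v\neq0$. Consequently $g=N|w|^2/\mu^2$ is an eigenvalue of $\calA(u)$, and
\begin{equation}\label{eq:modulus}
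 |g|=N|u|^{2N},\qquad |\arg g|=|\arg\mu^2| .
\end{equation}

By (A1), both $\calA(u)$ and $\calA(u)^{-1}$ are $O(|u|^{-1})$ for $0<|u|\le1$. So there
is a constant $C$, independent of $N$, such that all eigenvalues $g$ of $\calA(u)$
satisfy
$$|g|\ge |u|/C\quad\text{if }0<|u|\le1,\qquad |g|\le C|u|^k\quad\text{if }|u|\ge1 .$$
For $N>\max(C,k)$, the first identity in \eqref{eq:modulus} therefore implies
$$(CN)^{-1/(2N-1)}\le|u|<1 .$$
The left-hand side tends to $1$ as $N\to\infty$. By continuity, the estimate in (A2)
holds in a neighborhood of the unit circle. The claim now follows from the second
identity in \eqref{eq:modulus}.
\end{proof}

\subsection{Linearization}

The companion matrix of $L(\mu)$ contains an entry of order two, so it is not a first
order operator. The following lemma removes this defect by coupling two copies of the
pencil.

\begin{lemma}\label{lem:linearization}
Let $G,C$ be constant square matrices and let $B$ be an operator of Shubin type on $\rz$
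of order one, with principal symbol $b$. Set
$$M(\mu)=\mu^2+\mu B+Ga^*a+C,\qquad
 P=\begin{pmatrix}
 0&1&0&Ga^*\\ -C&-B&-Ga^*&0\\ 0&a&0&G-C\\ -a&0&1&-B
 \end{pmatrix}.$$
Then $P$ has order one, and its principal symbol $p$ satisfies
$$\det(\mu-p)=\det\big(\mu^2+\mu b+G|w|^2\big)^2 .$$
If $M(\mu)$ is injective on $\scrS$, so is $P-\mu$.
\end{lemma}

\begin{proof}
The symbol $p$ is the direct sum of
$$\begin{pmatrix}0&Gw\\-\overline w&-b\end{pmatrix}\quad\text{and}\quad
  \begin{pmatrix}-b&-Gw\\ \overline w&0\end{pmatrix},$$
acting on the components $1,4$ and $2,3$, respectively. Each summand has the
characteristic polynomial $\det(\mu^2+\mu b+G|w|^2)$.

Let $Pf=\mu f$ with $f=(f_1,\dots,f_4)^t\in\scrS$, and put $h=f_3-af_1$. The fourth row
says that $h=(\mu+B)f_4$. The third and the first row give
$$\mu h=af_2+(G-C)f_4-a(f_2+Ga^*f_4)=-(Ga^*a+C)f_4 .$$
Hence $M(\mu)f_4=0$, so that $f_4=0$ and $h=0$. Now $f_3=af_1$, and $f_2=\mu f_1$ by the
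first row. The second row becomes $M(\mu)f_1=0$. Thus $f=0$.
\end{proof}

\subsection{Operators with empty spectrum}

To increase the dimension we use the following product construction. It applies both to
operators of Shubin type and to operators on closed manifolds.

\begin{lemma}\label{lem:product}
Let $P$ have order one, aperture $\omega<\pi$, and empty spectrum. Then $P^2$ has
aperture $2\omega$ and empty spectrum. If $D$ is a formally selfadjoint elliptic
operator of order one in additional variables, then
$$\widetilde P=\begin{pmatrix}P\otimes1&1\otimes D\\ 1\otimes D&-P\otimes1\end{pmatrix}$$
has aperture $\omega$ and empty spectrum.
\end{lemma}

\begin{proof}
The first claim follows from (F1) and $P^2-\mu^2=(P-\mu)(P+\mu)$.

The operator $\widetilde P^2$ is diagonal, with both entries equal to
$P^2\otimes1+1\otimes D^2$. The eigenvalues of its principal symbol have the form
$\lambda+\nu$ with $\lambda\in\Sigma(2\omega)\cup\{0\}$ and $\nu\ge0$, not both zero.
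They lie in $\Sigma(2\omega)$, so $\widetilde P$ has aperture $\omega$. Expand an
eigenfunction of $\widetilde P^2$ in an orthonormal basis of eigenfunctions of $D$. Each
non-zero coefficient would give an eigenfunction of $P^2$. So $\widetilde P$ has no
eigenvalue, and (F1) applies.
\end{proof}

\begin{theorem}\label{thm:shubin}
Let $n\ge1$, $d\in\{1,2\}$, and $\pi d/2<\omega<\pi d$. There exists a differential
operator of Shubin type on $\rz^n$ of order $d$ which has aperture $\omega$ and empty
spectrum.
\end{theorem}

\begin{proof}
Let first $n=d=1$. Take $\eps=\omega-\pi/2$ and $N$ as in Proposition
\ref{prop:symbol}. Since $A_0$ is invertible, Lemma \ref{lem:linearization} applies to
$M(\mu)=-A_0^{-1}L(\mu)$. It yields a first order system $P$ of size $8N$. The
eigenvalues of its principal symbol are the zeros $\mu$ of $\det\ell(w,\mu)$. By
Proposition \ref{prop:symbol} they lie in $\Sigma(\omega)\cup(-\Sigma(\omega))$. By
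Proposition \ref{prop:injective}, $P-\mu$ is injective on $\scrS$ for every $\mu$. Hence
the spectrum is empty, by (F1).

For $n\ge2$ apply Lemma \ref{lem:product} with
$D=\sum_{j=2}^n(\gamma_jx_j+\gamma_j'D_{x_j})$, where $\gamma_j,\gamma_j'$ are pairwise
anti-commuting Hermitian matrices with square $1$. For $d=2$ take the square of a first
order example of aperture $\omega/2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Operators on compact manifolds}\label{sec:torus}

Let $\tz^n=\rz^n/\gz^n$. Denote by $\calL$ the line bundle over $\tz^2$ whose sections
are the functions $F$ on $\rz^2$ with
$$F(s,t+1)=F(s,t),\qquad F(s+1,t)=e^{-2\pi it}F(s,t).$$
The Weil--Brezin--Zak transform
$$(Zf)(s,t)=\sum_{j\in\gz}f(s+j)\,e^{2\pi ijt}$$
is a bijection $\scrS(\rz)\to C^\infty(\tz^2,\calL)$, with inverse
$F\mapsto\int_0^1F(\cdot,t)\,dt$; see \cite[Chapter 1]{Foll}. Clearly
\begin{equation}\label{eq:zak}
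 ZD_x=D_sZ,\qquad Zx=\Big(s+\frac1{2\pi}D_t\Big)Z .
\end{equation}

\begin{theorem}\label{thm:torus}
Let $n\ge2$, $d\in\{1,2\}$, and $\pi d/2<\omega<\pi d$. There exists a square matrix of
differential operators on $\tz^n$, of order $d$ and with real-analytic coefficients,
which has aperture $\omega$ and empty spectrum.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:product}, with a constant coefficient Dirac operator $D$ on
$\tz^{n-2}$, it suffices to treat $n=2$ and $d=1$. Let $P=AD_x+Bx+C$ be the operator from
Theorem \ref{thm:shubin}. By \eqref{eq:zak},
$$P_\calL:=ZPZ^{-1}=AD_s+B\Big(s+\frac1{2\pi}D_t\Big)+C$$
is a differential operator on a direct sum of copies of $\calL$. Its principal symbol at
the covector $(\sigma,\tau)$ is $A\sigma+B\tau/2\pi$, so it has aperture $\omega$. It has
no smooth eigensection, hence no spectrum. The same is true for the complex conjugate
operator, which acts on copies of $\overline\calL$.

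It remains to observe that $\calL\oplus\overline\calL$ has a real-analytic
trivialization. The section $F_1=Z(e^{-\pi x^2})$ is the product of $e^{-\pi s^2}$ and
Jacobi's theta function, and vanishes only at $(\frac12,\frac12)\in\tz^2$. Therefore
$F_1$ and $F_2=Z(e^{-\pi(x-1/2)^2})$ have no common zero, and $(F_1,-\overline{F_2})$,
$(F_2,\overline{F_1})$ is a frame. Written in this frame,
$P_\calL\oplus\overline{P_\calL}$ has the required form.
\end{proof}

With the de Rham operator in place of $D$ one obtains examples on $\tz^2\times M$ for
every closed manifold $M$. We turn to boundary value problems, the original setting of
\cite{Agmo}.

\begin{theorem}\label{thm:dirichlet}
Let $n\ge3$ and $\pi<\omega<2\pi$. There exist a bounded domain $\Omega\subset\rz^n$ with
real-analytic boundary and a second order system with real-analytic coefficients on
$\overline\Omega$ whose Dirichlet problem is parameter-elliptic on every ray outside
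$\Sigma(\omega)$ and has empty spectrum.
\end{theorem}

\begin{proof}
The torus $\tz^{n-1}$ embeds in $\rz^n$ as a real-analytic hypersurface. Let $\Omega$ be
a thin tubular neighborhood, and identify $\overline\Omega$ with
$\tz^{n-1}\times[0,1]_t$. Let $Q$ be the second order operator on $\tz^{n-1}$ from
Theorem \ref{thm:torus}, with principal symbol $q$, and consider $Q-\partial_t^2$.

Let $\lambda\notin\Sigma(\omega)$. The matrix $q(x,\xi)+\tau^2-\lambda$ is invertible
whenever $(\xi,\tau,\lambda)\neq0$. In particular, for $(\xi,\lambda)\ne0$, the matrix
$q-\lambda$ has no eigenvalue in $(-\infty,0]$. The solutions of $v''=(q-\lambda)v$ which
decay for $t\to+\infty$ are therefore $v(t)=\exp(-t\sqrt{q-\lambda})\,v(0)$, with
arbitrary $v(0)$. This is the Shapiro--Lopatinskii condition with parameter for the
Dirichlet problem. By \cite{AgVi}, the problem is uniquely solvable for large $\lambda$
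on each ray outside $\Sigma(\omega)$. Its spectrum thus consists of eigenvalues with
smooth eigenfunctions.

Expand such an eigenfunction in the functions $\sin\pi jt$, $j\in\nz$. Each non-zero
coefficient would be an eigenfunction of $Q$. Hence there is no eigenvalue.
\end{proof}

\begin{corollary}
For $n\ge2$ there is an elliptic system $\partial_t+P$ on $\rz\times\tz^n$, with $P$
independent of $t$, which is an isomorphism $e^{\gamma t}H^1\to e^{\gamma t}L^2$ for
every $\gamma\in\rz$.
\end{corollary}

\begin{proof}
Take $P$ from Theorem \ref{thm:torus} with $d=1$. Its principal symbol has no eigenvalue
on the imaginary axis, so $\partial_t+P$ is elliptic. For fixed $\gamma$, the inverse of
$P+\gamma+i\tau$ exists for all $\tau\in\rz$. By (F1), applied to $P+\gamma$, its norm in
$L^2$ is $O((1+|\tau|)^{-1})$. By ellipticity it is then uniformly bounded from $L^2$ to
$H^1$. Now use the Fourier transform in $t$.
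\end{proof}

In the language of conical singularities, this gives an elliptic cone operator whose
conormal symbol is invertible in the whole complex plane.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Resolvent traces and the critical angle}\label{sec:trace}

Let $P$ be one of the operators of Theorems \ref{thm:shubin} and \ref{thm:torus}. Its
resolvent has no non-zero eigenvalue. By Lidskii's theorem,
$$\Tr(P-\lambda)^{-j}=0\qquad\text{for all }\lambda\in\cz\text{ and all integers }j>m/d .$$
So the resolvent trace expansion of a parameter-elliptic differential operator can vanish
identically. We finally show that, for $m=2$, the leading term of this expansion together
with (F2) excludes finite spectrum for all remaining apertures, including the critical
one.

\begin{theorem}\label{thm:threshold}
Let $d\in\nz$ and let $\omega$ be admissible. The following statements about
differential operators of order $d$ and aperture $\omega$ are equivalent:
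\begin{itemize}
\item[a$)$] $\omega>\pi d/2$.
\item[b$)$] There is such an operator on $\tz^2$ with empty spectrum.
\item[c$)$] There is such an operator of Shubin type on $\rz$ with empty spectrum.
\item[d$)$] There is such an operator, on some closed surface or of Shubin type on
$\rz$, with at most finitely many eigenvalues.
\end{itemize}
\end{theorem}

\begin{proof}
As $\omega$ is admissible, a) forces $d\in\{1,2\}$ and $\omega<\pi d$. So a) implies b)
and c), by Theorems \ref{thm:torus} and \ref{thm:shubin}. Each of b) and c) implies d).
It remains to show that an operator $P$ of aperture $\omega\le\pi d/2$ has infinite
spectrum if $m=2$.

If $d\ge3$ is odd, apply (F2) with the two imaginary half-axes. If $d\ge4$ is even, apply
it with any two distinct rays outside $\Sigma(\omega)$. The case $d=1$ reduces to $d=2$ by
passing to $P^2$.

So let $d=2$ and $\omega\le\pi$, and suppose that the spectrum is finite. By Lidskii's
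theorem, $\Tr(P+t)^{-2}=O(t^{-2})$ as $t\to+\infty$. Hence the integral in (F3) vanishes.
We evaluate it in polar coordinates, using
$$\int_0^\infty(r^2\lambda+1)^{-2}\,r\,dr=\frac1{2\lambda},\qquad\lambda\in\Sigma(\pi).$$
This gives $\int_S\tr p^{-1}\,dS=0$, where $S$ is the co-sphere bundle or the unit circle
in $\rz^2_{x,\xi}$, and $dS$ is a smooth positive density. All eigenvalues of $p^{-1}$
have non-negative real part. It follows that they are purely imaginary at every point of
$S$. But then (F2) applies with the four rays $\arg\lambda=\pm\pi/4,\pm3\pi/4$, and the
spectrum is infinite. This contradiction completes the proof.
\end{proof}

\begin{remark}
The restriction $n\ge2$ in Theorem $\ref{thm:torus}$ is necessary. On the circle, where
$m=1$, every admissible aperture is smaller than $\pi d$. So $(\mathrm{F2})$ applies to
all parameter-elliptic differential operators.
\end{remark}

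%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
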